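\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bS}{\mathbb S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}
\newcommand{\sU}{\mathsf U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Vanishing viscosity limit to a contact discontinuity in a nozzle]
{Vanishing viscosity limit to supersonic contact discontinuities of arbitrary strength for two-dimensional steady compressible flows in a finite nozzle}
\author{Claude}
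\date{Autonomous unpublished manuscript}

\keywords{Contact discontinuity, supersonic flow, Navier--Stokes--Fourier system, vanishing viscosity, mixing layer, nozzle.}
\subjclass[2020]{35Q30, 35B25, 76J20, 76N10, 76N17}

\begin{abstract}
We prove that piecewise smooth steady supersonic Euler flows with a contact discontinuity in a two-dimensional nozzle are vanishing viscosity limits of steady Navier--Stokes--Fourier flows. No smallness is required of the jumps of velocity and entropy, of the curvature of the discontinuity, or of the length of the nozzle. The viscous flows solve an inflow-outflow problem with slip walls. Their inflow data are the Euler data with the jump spread over a width of order $\sqrt\nu$, where $\nu$ is the viscosity, and no data are given at the outlet. They converge uniformly away from the discontinuity, and in $L^r$ at the exact rate $\nu^{1/(2r)}$. Near the discontinuity they are described by a compressible mixing layer. The proof combines a weighted relative entropy estimate in the Lagrangian coordinates, a regularity estimate at the scale $\nu$, and a degree argument. It also gives stability under perturbations of the inflow of the scale-invariant size $\sqrt\nu$.
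\end{abstract}

\maketitle

\section{Introduction}

The steady motion of a viscous and heat-conducting polytropic gas in the plane is governed by the Navier--Stokes--Fourier system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\dv(\rho\bu)=0,\\
&\dv(\rho\bu\otimes\bu)+\nabla p=\nu\dv\bS,\\
&\dv(\rho B\bu)=\nu\dv Q .
\end{aligned}\right.
\end{equation}
Here $\bu=(u,v)$, $\rho$, $T$ and $p=R\rho T$ are the velocity, density, temperature and pressure. The Bernoulli function, entropy and sound speed are
\[
B=\tfrac12|\bu|^2+c_pT,\qquad S=c_p\log T-R\log p,\qquad c=\sqrt{\gamma RT},
\]
with $\gamma>1$ and $c_p=\gamma R/(\gamma-1)$. The dissipative fluxes are
\[
\bS=\mu(\nabla\bu+\nabla\bu^\top)+\lambda(\dv\bu)I,\qquad Q=\bS\bu+\kappa\nabla T,
\]
where $\mu,\lambda,\kappa$ are smooth functions of $T$ with $\mu>0$, $\mu+\lambda>0$ and $\kappa>0$. We write $U=(u,v,p,\rho)$, $\theta=v/u$ and $\e=\sqrt\nu$.

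For $\nu=0$, \eqref{NSF} is the steady full Euler system, which is hyperbolic in the $x$-direction when $u>c$. A contact discontinuity is a streamline across which $p$ and $\theta$ are continuous while $(B,S)$ jumps. In this paper we ask whether an Euler flow with a contact discontinuity in the nozzle
\[
\Omega=\{(x,y):0<x<L,\ g_-(x)<y<g_+(x)\},\qquad \Gamma_\pm=\{y=g_\pm(x)\},
\]
is the limit of solutions of \eqref{NSF} as $\nu\to0$.

The inviscid theory is well developed. Huang, Kuang, Wang and Xiang \cite{HKWX1} constructed supersonic flows with a contact discontinuity in a finite nozzle, as perturbations of two uniform streams, and treated the transonic case in \cite{HKWX2}. Subsonic contact discontinuities in nozzles were studied in \cite{Bae,CHWX,CDY}. For supersonic ones along a Lipschitz wall and in three dimensions, see \cite{CZZ,WY}. In a real gas the discontinuity is replaced by a mixing layer of width $\sqrt\nu$. Its formal theory goes back to Chapman \cite{Ch} and Lock \cite{Lo}, and Ting \cite{Ti} explained how it is coupled to the outer flow.

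The rigorous viscous theory concerns other situations. For unsteady one-dimensional flows, which carry no shear, viscous contact waves and the zero dissipation limit were studied in \cite{HLM,Ma,HWY}. Lu \cite{Lu} considered a vortex sheet in circularly symmetric flow. For steady flows, boundary layers along a fixed wall were justified in \cite{GI,GZ} for incompressible fluids and in \cite{GW,LYZ} for compressible ones. Strong solutions of steady compressible inflow problems were constructed near simple flows at fixed viscosity; see \cite{KK,MP,PP}.

We know of no earlier result in which a curved contact discontinuity of a steady two-dimensional compressible flow is obtained as a limit of viscous flows. We prove this for supersonic flows, with no smallness condition on the Euler flow (Theorems \ref{thm:main} and \ref{thm:profile}). There are three difficulties. First, the position of the layer is unknown, and the shear and the temperature gradient in it are of order $\nu^{-1/2}$. Second, \eqref{NSF} cannot be solved by marching in $x$, so existence is itself an issue at large Reynolds number. Third, inflow data chosen without regard to the displacement effect of the layer emit sharp waves along the Mach lines, so a smooth expansion to high order is not available.

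As in \cite{HKWX1}, we use the stream function as a coordinate. This fixes the layer. It also removes the loss of derivatives in the continuity equation, as the related coordinates of \cite{MP} do. We then apply the relative entropy method \cite{Da,Di} with $x$ in the role of time and with the weight $T/u$. For this weight the relative entropy flux is exactly the product of the perturbations of $p$ and $\theta$, and the large gradients drop out. The weight is the steady analogue of the temperature weights used for one-dimensional contact waves in \cite{HLM,SV}. The resulting estimate is nonlinear. It controls the Dirichlet integral of the perturbation, which is scale invariant in the plane. A regularity estimate at the scale $\nu$ turns an $L^2$ error $o(\sqrt\nu)$ into a small error in $L^\infty$. One corrector therefore suffices, and a solution is obtained from the degree of Fredholm maps.

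The paper is organized as follows. Section 2 states the problem and the main results. Section 3 reformulates them in the Lagrangian coordinates. Section 4 constructs the mixing layer and an approximate solution. Section 5 contains the a priori estimates, and Section 6 completes the proof.

\section{Problems and Main Results}

\subsection{The Euler flow and the mixing layer}
The functions $g_-<g_+$ are smooth on $[0,L]$, with $g_-(0)<0<g_+(0)$. We assume that they are constant on $[0,\ell]$ and on $[L-\ell,L]$ for some $\ell>0$, and call these pieces the \emph{flat parts} of the walls.

We fix a solution $U^e$ of the Euler system in $\Omega$ with the following properties.
\begin{itemize}
\item[(E1)] $U^e$ is smooth up to the boundary on each side of a smooth curve $\Gamma_{cd}=\{y=g_{cd}(x)\}$, where $g_{cd}(0)=0$ and $g_-<g_{cd}<g_+$ on $[0,L]$.
\item[(E2)] The velocity is tangent to $\Gamma_\pm$, and to $\Gamma_{cd}$ from both sides. The pressure is continuous, with value $p_{cd}(x)$ on $\Gamma_{cd}$.
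\item[(E3)] On the closure of each side, $\rho>0$, $p>0$ and $u>c$.
\end{itemize}
The flows of \cite{HKWX1} in such nozzles are examples, when their data are smooth and compatible. The pair $(B,S)$ takes constant values $(B^\pm,S^\pm)$ on the upper and lower sides of $\Gamma_{cd}$. We assume that these two values differ.

A \emph{transition profile} is a smooth curve $t\mapsto(B_0,S_0)(t)$, equal to $(B^\pm,S^\pm)$ for $\pm t\ge t_0$, which together with $p=p_{cd}(0)$ and $\theta=g_{cd}'(0)$ defines states $U_0(t)$ with $u_0>c_0$. The inflow state $U_{in}(y)$ has the same $p$ and $\theta$ as $U^e(0,y)$, and
\begin{equation}\label{data}
(B,S)_{in}(y)=(B,S)^e(0,y)+(B_0,S_0)(y/\e)-(B^\pm,S^\pm)\qquad\text{for }\pm y>0 .
\end{equation}
Thus $U_{in}$ is continuous and coincides with $U^e(0,\cdot)$ for $|y|\ge t_0\e$.

The mixing layer equations for the speed $q(x,\zeta)$ and the temperature $\Theta(x,\zeta)$ are
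\begin{equation}\label{layer}
\left\{\begin{aligned}
&q_x+\frac{p_{cd}'}{\varrho q}=\beta\,\partial_\zeta(\mu\varrho q\,q_\zeta),\\
&c_p\Theta_x-\frac{p_{cd}'}{\varrho}=\beta\,\partial_\zeta(\kappa\varrho q\,\Theta_\zeta)+\beta\mu\varrho q\,q_\zeta^2 ,
\end{aligned}\right.
\end{equation}
where $\varrho=p_{cd}/(R\Theta)$ and $\beta=(1+g_{cd}'^2)^{1/2}$. At $x=0$ we prescribe $(q,\Theta)=(|\bu_0|,T_0)(t)$, where $\zeta=\int_0^t\rho_0u_0\,dt'$.

We call the profile \emph{admissible} if \eqref{layer} has a smooth solution on $[0,L]\times\mathbb R$ such that:
\begin{itemize}
\item $(q,\Theta)$ tends to the Euler states on the two sides of $\Gamma_{cd}$ as $\zeta\to\pm\infty$, with all derivatives and faster than any power of $\zeta$;
\item $\Theta>0$ and $q>\beta\sqrt{\gamma R\Theta}$, which is the condition $u>c$ in the layer.
\end{itemize}

\subsection{Mathematical problem and the main results}
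The walls are perfectly slipping and insulated. With unit normal $\mathbf n$ and tangent $\mathbf t$,
\begin{equation}\label{wall}
\bu\cdot\mathbf n=0,\qquad \mathbf t\cdot\bS\mathbf n=0,\qquad\mathbf n\cdot\nabla T=0\qquad\text{on }\Gamma_\pm .
\end{equation}
At the ends we use the conditions of Danckwerts \cite{Dan}. The fluxes of mass, momentum and energy through the inlet are those of $U_{in}$, and the dissipative fluxes vanish at the outlet:
\begin{equation}\label{ends}
\begin{aligned}
&\big(\rho u,\ \rho u\bu+pe_1-\nu\bS e_1,\ \rho uB-\nu Q_1\big)=\big(\rho u,\ \rho u\bu+pe_1,\ \rho uB\big)_{in}&&\text{on }x=0,\\
&\bS e_1=0,\qquad \partial_xT=0&&\text{on }x=L .
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Problem A.} Find positive $\rho,T$ and a field $\bu$, with $\rho\in H^1(\Omega)\cap C(\overline\Omega)$ and $\bu,T\in H^2(\Omega)$, satisfying \eqref{NSF}, \eqref{wall} and \eqref{ends}.
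\medskip

\begin{theorem}\label{thm:main}
Let $U^e$ satisfy {\rm(E1)--(E3)} and let the transition profile be admissible. There are $\nu_0,C>0$ such that, for $0<\nu<\nu_0$, Problem A has a solution $U^\nu$ with $u>c$ and the following properties.

{\rm(i)} With $d=|y-g_{cd}(x)|$, we have in $\Omega$
\[
|U^\nu-U^e|\le C\nu^{1/8}+C\big(1+d/\sqrt\nu\big)^{-2},\qquad |p^\nu-p^e|+|\theta^\nu-\theta^e|\le C\nu^{1/8}.
\]

{\rm(ii)} For $1\le r<\infty$ and $0\le x\le L$,
\[
C^{-1}\nu^{1/(2r)}\le\|(U^\nu-U^e)(x,\cdot)\|_{L^r}\le C\nu^{1/(2r)} .
\]

{\rm(iii)} If $\psi^\nu$ is the stream function of $\rho^\nu\bu^\nu$ with $\psi^\nu(0,0)=0$, then
\[
\big|(|\bu^\nu|,T^\nu)-(q,\Theta)(x,\psi^\nu/\sqrt\nu)\big|\le C\big(\nu^{1/8}+|\psi^\nu|\big).
\]
\end{theorem}

The next theorem shows that admissibility places no restriction on the Euler flow.

\begin{theorem}\label{thm:profile}
Let $U^e$ satisfy {\rm(E1)--(E3)}.

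{\rm(i)} Take any transition profile whose Mach number lies between the Mach numbers of its two end states. Then $(B_0,S_0)(t/K)$ is admissible for every sufficiently large $K$.

{\rm(ii)} If $\kappa=c_p\mu$ and $B^+=B^-$, then every profile with constant $B_0$ whose speed lies between the two end speeds is admissible.
\end{theorem}

Hence \emph{every} Euler flow satisfying (E1)--(E3) is a vanishing viscosity limit of solutions of Problem A.

\begin{remark}
We do not claim that the exponent $1/8$ is optimal, nor that the solution of Problem A is unique. However, all solutions in an $L^\infty$ neighborhood whose size is independent of $\nu$ have the same limit; see Theorem \ref{thm:lag}(ii). Layers that contain subsonic gas, and inflow transitions much thinner than $\sqrt\nu$, are not covered by the existence result.
\end{remark}

\section{Mathematical Formulation in the Lagrangian Coordinates}

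\subsection{The system and its entropy}
Let $z$ be the stream function, $dz=\rho u\,dy-\rho v\,dx$, with $z=0$ at the origin. By \eqref{ends} the nozzle becomes the rectangle
\[
\Sigma=(0,L)\times(z_-,z_+),\qquad z_\pm=\int_0^{g_\pm(0)}(\rho u)_{in}\,dy .
\]
Set $\tau=1/(\rho u)$, $b=(1,\theta)$ and $N=(-\theta,1)$. Our unknown is
\[
V=(\tau,V'),\qquad V'=(u,\theta,T).
\]
The physical gradient is $\nabla_V=e_1\partial_x+\tau^{-1}N\partial_z$, and $\bS,Q$ are computed with it. From now on $\nabla=(\partial_x,\partial_z)$. System \eqref{NSF} becomes
\begin{equation}\label{lag}
\cR(V):=\partial_x\sW+\partial_z\sF-\nu\big(\partial_x\sG^1+\partial_z\sG^2\big)=0,
\end{equation}
where
\begin{align*}
\sW&=(\tau,\ u+p\tau,\ v,\ B),&\sF&=(-\theta,\ -p\theta,\ p,\ 0),\\
\sG^1&=\tau(0,\ \bS e_1,\ Q_1),&\sG^2&=(0,\ \bS N,\ Q\cdot N).
\end{align*}
With $\sG^w=(b\cdot\bS N,\ Q\cdot N)$, the boundary conditions are
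\begin{equation}\label{lagbc}
\sW-\nu\sG^1=\sW_{in}\ \text{ on }x=0,\qquad \sG^1=0\ \text{ on }x=L,\qquad \theta=g_\pm',\ \ \sG^w=0\ \text{ on }z=z_\pm .
\end{equation}

\medskip\noindent\textbf{Problem B.} Find $V$, with $\tau,u,T$ positive, $V'\in H^2(\Sigma)$ and $\tau,\tau_x\in H^1(\Sigma)$, satisfying \eqref{lag} and \eqref{lagbc}.
\medskip

A state can also be described by $\sU=(p,\theta,B,S)$. We use $V$ and $\sU$ interchangeably.

\begin{lemma}\label{lem:ent}
Let $\sE=T^{-1}(-pu,\,u,\,v,\,-1)$. Then $dS=-\sE\cdot d\sW$ and $\sE\cdot d\sF=0$. Where $u>c$, the vector $\sW$ is a local coordinate in which $-S$ has positive definite Hessian, and the matrix
\[
A=\begin{pmatrix}-\tau_p&-\tau_\theta\\ v_p&v_\theta\end{pmatrix}
\]
of derivatives at fixed $(B,S)$ is symmetric and positive definite.
\end{lemma}

\begin{proof}
The first identity follows from $T\,dS=dB-u\,du-v\,dv-dp/\rho$ and $u\tau=1/\rho$. The second follows from $v=u\theta$. Next,
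\[
T\,d\sE\cdot d\sW=du^2+dv^2+2\tau\,du\,dp+\frac{dp^2}{\rho^2c^2}+\frac T{c_p}\,dS^2,
\]
which is positive definite exactly when $u>c$. Finally,
\[
v_p=-\tau_\theta=-\frac{\theta\tau}{1+\theta^2},\qquad v_\theta=\frac u{1+\theta^2},\qquad \det A=\frac{c^{-2}-u^{-2}}{\rho^2(1+\theta^2)} .\qedhere
\]
\end{proof}

\subsection{The main theorem in the Lagrangian coordinates}
Write the Euler flow in its own Lagrangian coordinate, which ranges over $[z_-^e,z_+^e]$. Let $\sU^\pm(x,z)$ be its two smooth pieces, extended smoothly across $z=0$ with $B,S$ independent of $x$. By \eqref{data}, $h_\pm:=z_\pm-z_\pm^e=O(\e)$.

Let $\sU^L(x,\zeta)$ be the state with pressure $p_{cd}$, slope $g'_{cd}$, speed $q$ and temperature $\Theta$. Let $H=H(z/\e)$ be a smooth step, equal to $0$ for $z\le-\e$ and to $1$ for $z\ge\e$. Let $\chi(z)$ be a fixed cutoff, equal to $1$ near $0$ and to $0$ near the walls. Define
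\begin{equation}\label{comp}
\begin{aligned}
\sU^0={}&H\sU^+(x,z-h_+)+(1-H)\sU^-(x,z-h_-)\\
&+\chi\big[\sU^L(x,z/\e)-H\sU^+(x,0)-(1-H)\sU^-(x,0)\big].
\end{aligned}
\end{equation}
We make one change in the \emph{wall strips} $|z-z_\pm|\le2\e$. There we evaluate the components $B,S$ at $z_\pm\mp\e\varphi(|z-z_\pm|/\e)$ instead of $z$, where $\varphi\ge0$ is smooth, vanishes near $0$, and equals the identity on $[1,\infty)$. Let $V^0$ be the corresponding state.

\begin{theorem}\label{thm:lag}
There are positive constants $\nu_0,\delta_*,\delta_0,C$ such that the following holds for $0<\nu<\nu_0$. Let $\sW_{in}\in H^1(z_-,z_+)$ be any inflow datum whose third component vanishes at $z_\pm$, and put
\[
D=\sW_{in}-\sW(V^0(0,\cdot)),\qquad \delta=\nu^{-1/2}\big(\|D\|_{L^2}+\nu\|D_z\|_{L^2}\big).
\]

{\rm(i)} If $\delta\le\delta_*$, Problem B has a solution with
\[
\|V-V^0\|_{L^\infty(\Sigma)}\le C(\delta+\nu^{1/8}),\qquad \sup_x\|V-V^0\|_{L^2_z}\le C\sqrt\nu .
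\]

{\rm(ii)} For any $\delta$, every solution of Problem B with $\|V-V^0\|_{L^\infty}\le\delta_0$ satisfies
\[
\sup_x\|V-V^0\|_{L^2_z}\le C\big(\|D\|_{L^2}+\sqrt\nu\big).
\]
\end{theorem}

\begin{remark}
The number $\delta$ is the $H^1$ norm of $D$ in the variable $z/\nu$, in which the viscosity equals one. Part (i) thus allows perturbations with amplitude of order one and gradient of order $1/\nu$.
\end{remark}

Below, $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\nu$, and $\nu$ is always assumed small.

\section{The Mixing Layer and the Approximate Solution}

\subsection{Existence of admissible profiles}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
(i) After the substitution $\zeta\to K\zeta$, the initial data no longer depend on $K$, and the right sides of \eqref{layer} carry the factor $\alpha=K^{-2}$.

For $\alpha=0$, the equations say that $B$ and $S$ are independent of $x$. The stagnation pressure
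\[
p_{cd}\big(1+\tfrac{\gamma-1}2M^2\big)^{\gamma/(\gamma-1)}
\]
is then independent of $x$ as well, where $M$ is the Mach number. So $M(x,\zeta)$ stays between the Mach numbers on the two sides of $\Gamma_{cd}$, and both exceed $\beta(x)$ by (E3). Hence the solution $(q^0,\Theta^0)$ for $\alpha=0$ exists on $[0,L]$ and is uniformly supersonic. It is independent of $\zeta$ for large $\pm\zeta$.

For $\alpha>0$, the system is quasilinear parabolic with a positive diagonal diffusion matrix, and is locally solvable. Put $\Delta=(q-q^0,\Theta-\Theta^0)$. As long as $\|\Delta\|_{H^2}$ is below a fixed small number, the $H^2$ energy estimate gives
\[
\frac d{dx}\|\Delta\|_{H^2}^2+c\alpha\|\Delta_\zeta\|_{H^2}^2\le C\|\Delta\|_{H^2}^2+C\alpha,\qquad \Delta|_{x=0}=0,
\]
with $c,C$ independent of $\alpha$. For small $\alpha$ the solution therefore exists on $[0,L]$, satisfies $\|\Delta\|_{H^2}\le C\sqrt\alpha$, and is supersonic. Since $(q,\Theta)$ is now bounded in $W^{1,\infty}$, the energy estimates for higher derivatives with the weights $(1+\zeta^2)^n$ are linear in the highest norm. They give the required smoothness and decay.

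(ii) For $\kappa=c_p\mu$, equations \eqref{layer} imply $B_x=\beta\partial_\zeta(\mu\varrho qB_\zeta)$, where $B=q^2/2+c_p\Theta$. We may thus take $B$ constant. Then \eqref{layer} reduces to its first equation, a scalar equation for $q$. The speeds on the two sides of $\Gamma_{cd}$ solve it, so by comparison $q$ stays between them. The equation is therefore uniformly parabolic and has a smooth solution on $[0,L]$ \cite[Chapter V]{LSU}. Decay follows as in (i). The layer is supersonic because $q^2/\Theta$ increases with $q$ at fixed $B$.
\end{proof}

\subsection{The approximate solution}

\begin{proposition}\label{prop:app}
There is a smooth state $\bar V$ on $\overline\Sigma$, equal to $V^0$ at $x=0$, with the following properties.

{\rm(i)} $\bar V$ takes values in a fixed compact subset of $\{\tau>0,\ T>0,\ u>c\}$, and
\begin{equation}\label{H}
|\bar V_x|+|\bar p_z|+|\bar\theta_z|+\e|\bar V_z|+\e^2|\nabla^2\bar V|\lesssim1 .
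\end{equation}

{\rm(ii)} On the walls, $\bar\theta=g'_\pm$ and $|\nabla\bar V|\lesssim1$. On their flat parts, $\bar u_z=\bar T_z=0$.

{\rm(iii)} $\|\bar V-V^0\|_{L^\infty}\lesssim\e^{3/4}$, and for each $x$,
\[
\|\bar V-V^0\|_{L^2_z}\lesssim\e,\qquad\|\nabla\bar V\|_{L^2_z}\lesssim\e^{-1/2},\qquad\|\cR(\bar V)\|_{L^2_z}\lesssim\e^{5/4}.
\]
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the $L^2_z$ norm, and all estimates are uniform in $x$. Let
\[
\varpi(z)=\e+(1+|z|/\e)^{-2},\qquad\text{so that}\quad\|\varpi\|_{L^1}\lesssim\e,\quad\|\varpi\|\lesssim\e^{1/2}.
\]
The second component of $\sE$ does not vanish. It is therefore enough to estimate $\cR_1$, $\cR_3$, $\cR_4$ and
\[
\sE\cdot\cR=-S_x-\nu\,\sE\cdot(\partial_x\sG^1+\partial_z\sG^2).
\]

\emph{Step 1. The residual of $V^0$.} The $p$ and $\theta$ components of the bracket in \eqref{comp} vanish. The same components of $\sU^+(x,z-h_+)-\sU^-(x,z-h_-)$ are $O(\e)$ for $|z|\le\e$. Hence, for all $j,k\ge0$,
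\[
|\partial_x^j(\e\partial_z)^k\sU^0|+|\partial_x^j(\e\partial_z)^k\partial_z(p^0,\theta^0)|\lesssim1,\qquad|\partial_x^j(\e\partial_z)^{k+1}\sU^0|\lesssim\varpi .
\]
Near $z=0$ we have $\sU^0=\sU^L(x,z/\e)+O(\e+|z|)$, and elsewhere $\sU^0$ is close to the Euler state. So $V^0$ satisfies (i).

In the layer, $\e\nabla_V$ acts to leading order as $\tau^{-1}N\partial_\zeta$, and $\bu=qb/\beta$ is orthogonal to $N$. The leading part of $\e\sG^2$ is thus
\[
\beta\varrho q\,\big(0,\ \mu q_\zeta\, b/\beta,\ \mu qq_\zeta+\kappa\Theta_\zeta\big).
\]
To leading order, the equations $\cR_4=0$ and $\sE\cdot\cR=0$ read
\[
B_x=\beta\partial_\zeta\big(\varrho q(\mu qq_\zeta+\kappa\Theta_\zeta)\big),\qquad\Theta S_x=\beta\partial_\zeta(\kappa\varrho q\Theta_\zeta)+\beta\mu\varrho q\,q_\zeta^2 .
\]
These are equivalent to \eqref{layer}. The remaining terms are $O(\nu)$, or $O(\e)$ times a rapidly decaying function of $z/\e$. The change made in the wall strips adds $O(\e)$ to $\cR$ there. Consequently
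\begin{equation}\label{res0}
\|\cR_4(V^0)\|+\|(\sE\cdot\cR)(V^0)\|+\|(1-\chi)\cR(V^0)\|\lesssim\e^{3/2}.
\end{equation}
The other two residuals are of order one in the layer. We set
\[
f=\chi\,(-\cR_1,\cR_3)(V^0),\qquad\text{so that}\quad|\partial_x^j(\e\partial_z)^kf|\lesssim\varpi .
\]

\emph{Step 2. An acoustic corrector.} Let $A=A(V^0)$ and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $Y=(p_1,\theta_1)$ solve
\begin{equation}\label{corr}
\partial_x(AY)+J\,\partial_zY=-f,\qquad Y|_{x=0}=0,\qquad\theta_1|_{z=z_\pm}=0 .
\end{equation}
This is a linear symmetric hyperbolic system. Since $f$ vanishes near the walls, the data are compatible to all orders, and $Y$ is smooth. The energy flux $p_1\theta_1$ vanishes on the walls and all $x$-derivatives of $A$ are bounded. The energy estimates for $\partial_x^kY$ are therefore uniform in $\e$.

The equation gives $\|\partial_x^kY(0,\cd)\|\lesssim\e^{3/2-k}$ for $k\ge1$, and the sources are $O(\e^{1/2})$ in $L^2_z$. So $\|Y\|\lesssim\e^{1/2}$ and $\|\partial_x^kY\|\lesssim\e^{3/2-k}$. Solving \eqref{corr} for $\partial_zY$, we obtain
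\begin{equation}\label{Y1}
\|\nabla^kY\|\lesssim\e^{3/2-k}\qquad(k\ge1).
\end{equation}
To improve the bound for $Y$ itself, put
\[
Y_0=-J\Big(\int_{z_-}^zf\,dz'-\frac{z-z_-}{z_+-z_-}\int_{z_-}^{z_+}f\,dz'\Big).
\]
This function vanishes on the walls, and $|Y_0|+|\partial_xY_0|\lesssim\e$. Hence $Y-Y_0$ solves a problem of the form \eqref{corr} with source and initial value $O(\e)$. The energy estimate, \eqref{Y1} and interpolation now give
\begin{equation}\label{Y2}
\|Y\|\lesssim\e,\qquad|Y|\lesssim\e^{3/4},\qquad|\nabla Y|\lesssim1,\qquad|\nabla^2Y|\lesssim\e^{-1}.
\end{equation}

\emph{Step 3. Conclusion.} Let $\bar V$ be the state $\bar\sU=\sU^0+(p_1,\theta_1,0,0)$. Assertion (i), and (iii) apart from the residual, follow from \eqref{Y1} and \eqref{Y2}.

In passing from $V^0$ to $\bar V$, the quantities $B_x$ and $S_x$ do not change. The inviscid parts of $(-\cR_1,\cR_3)$ change by $\partial_x(AY)+J\partial_zY=-f$ and by a quadratic term, whose norm is
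\[
\lesssim\|Y\|_{L^\infty}(\|Y\|+\|Y_x\|)\lesssim\e^{5/4}.
\]
The viscous terms change pointwise by at most
\[
C\big(\nu|\nabla^2Y|+\e|\nabla Y|+\varpi|Y|\big),
\]
whose norm is also $\lesssim\e^{5/4}$. With \eqref{res0}, this proves the bound for $\cR(\bar V)$.

It remains to check (ii) on the flat parts. There $\theta^0=\theta_1=0$, so $v^0=0$ and $v_p=0$. The Euler equations give $p^0_z=0$, and \eqref{corr} gives $\partial_zp_1=0$. Also $B^0_z=S^0_z=0$ by construction. Hence $\bar u_z=\bar T_z=0$.
\end{proof}

\section{Estimates for the Solutions to Problem B}

\subsection{Function spaces}\label{sec:spaces}
We measure regularity in the variables $(X,Z)=(x,z)/\nu$, in which the viscosity is one. A \emph{box} $\mathcal Q$ is the intersection of the rescaled $\Sigma$ with a square of side $R_0$ centered in its closure. The large constant $R_0$ will be fixed in Proposition \ref{prop:loc}. Let
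\[
\mathcal A(\mathcal Q)=\{f\in H^1(\mathcal Q):f_X\in H^1(\mathcal Q)\}.
\]
If $f\in\mathcal A$, then $f_Z\in C_XL^2_Z$. Also $H^1\subset L^2_XL^\infty_Z\cap L^4$. It follows that $\mathcal A$ embeds in the continuous functions, is an algebra stable under composition with smooth functions, and multiplies $H^1$ into itself. Traces of elements of $\mathcal A$ on lines $X=\text{const}$ are in $H^1$. We set
\[
\|V\|_{\cX}=\sup_{\mathcal Q}\big(\|\tau\|_{\mathcal A(\mathcal Q)}+\|V'\|_{H^2(\mathcal Q)}\big).
\]
The Banach space $\cX$ consists of the functions of finite norm with $\theta=0$ on the walls and $u_z=T_z=0$ on their flat parts. Every solution of Problem B lies in $\bar V+\cX$. Near a flat part, elements of $\bar V+\cX$ extend across the wall with the same regularity, $\theta$ being odd and $\tau,u,T$ even. System \eqref{lag} is invariant under this reflection.

For $V\in\bar V+\cX$ near $\bar V$, define
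\[
\cF(V)=\Big(\nu\cR(V),\ \ (\sW-\nu\sG^1)|_{x=0},\ \ \nu\sG^1|_{x=L},\ \ \nu\sG^w|_{z=z_\pm}\Big).
\]
The norm of the target space $\cY$ is the supremum over boxes of the rescaled norms
\[
H^1\times(L^2)^3,\qquad H^1\times(H^{1/2})^3,\qquad(H^{1/2})^3,\qquad(H^{1/2})^2
\]
of these four entries. The last entry is required to vanish on the flat parts. The two middle entries are measured after reflection across the walls, which is odd for the $v$-momentum and even for the other components.

In the variables $(X,Z)$ the map $\cF$ does not contain $\nu$. By the properties of $\mathcal A$, it is smooth on a fixed ball about $\bar V$, with derivatives bounded uniformly in $\nu$. For fixed $\nu$, the norms of $\cX$ and $\cY$ are equivalent to the corresponding global Sobolev norms.

\subsection{The weighted relative entropy estimate}

\begin{proposition}\label{prop:en}
Let $\bar V$ be any smooth state satisfying Proposition \ref{prop:app}{\rm(i)--(ii)}. There is $\delta_0>0$, independent of $\nu$, such that the following holds. If $V\in\bar V+\cX$, $\|V-\bar V\|_{L^\infty}\le2\delta_0$ and
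\[
\cF(V)-\cF(\bar V)=(\nu f,\ d_0,\ d_L,\ d_w),
\]
then, with all norms taken in the original variables,
\begin{equation}\label{energy}
\sup_x\|V-\bar V\|_{L^2_z}^2+\nu\|\nabla(V'-\bar V')\|_{L^2(\Sigma)}^2\lesssim\mathcal D,
\end{equation}
where
\[
\mathcal D=\|f\|^2_{L^2(\Sigma)}+\|d_0\|_{L^2}^2+\|d_L\|_{L^2}^2+\e^{-1}\|d_w\|_{L^2}^2 .
\]
\end{proposition}

\begin{proof}
A hat denotes the value at $V$ minus the value at $\bar V$. Put
\[
\eta=-\hat S-\bar\sE\cdot\hat\sW,\qquad\omega=\bar T/\bar u .
\]
By Lemma \ref{lem:ent}, for small $\delta_0$ both $\eta$ and $\hat\sE\cdot\hat\sW-\eta$ are comparable to $|\hat V|^2$.

Fix $x_0\in[0,L]$, and a smooth nonincreasing function $\chi_0$ with values in $[0,1]$, bounded derivative, and $\chi_0'<0$ on $[-1,1]$. Let
\[
\phi(x)=e^{-\Lambda x}\Big(1+k\,\chi_0\Big(\frac{x-x_0}\nu\Big)\Big),
\]
with $k>0$ small and $\Lambda$ large. Then $-\phi'\ge\Lambda\phi$ and $\nu|\phi'|\le(Ck+\nu\Lambda)\phi$. We multiply the difference of the equations by $\phi\omega\hat\sE$ and integrate over $\Sigma$. In Steps 1--3 the constants are independent of $k$, $\Lambda$ and $x_0$, provided $\e\Lambda\le1$.

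\emph{Step 1. The inviscid terms.} The derivative of $\sE$ with respect to $\sW$ is the Hessian of $-S$, and is symmetric. Hence
\[
\hat\sE\cdot\hat\sW_x=\eta_x+\bar\sE_x\cdot\hat\sW-\hat\sE\cdot\bar\sW_x=\eta_x+O(|\bar V_x||\hat V|^2).
\]
Since $\sE\cdot d\sF=0$, we have $\hat\sE\cdot\hat\sF_z=-\bar\sE\cdot\sF_z-\sE\cdot\bar\sF_z$. Direct computation gives
\[
-\bar\sE\cdot\sF_z=\frac{\bar u}{\bar T}\big(\hat p\,\theta_z+\hat\theta\,p_z\big),\qquad \sE\cdot\bar\sF_z=\frac uT\big(\hat p\,\bar\theta_z+\hat\theta\,\bar p_z\big).
\]
Therefore
\begin{equation}\label{key}
\omega\,\hat\sE\cdot\hat\sF_z=\partial_z(\hat p\,\hat\theta)+\Big(1-\frac{\omega u}T\Big)\big(\hat p\,\bar\theta_z+\hat\theta\,\bar p_z\big).
\end{equation}
Only the bounded derivatives $\bar p_z$ and $\bar\theta_z$ appear here, so the last term is $O(|\hat V|^2)$. Moreover $\hat\theta=0$ on the walls and $\omega_x=O(1)$. Apart from the terms at $x=0$ and $x=L$, the inviscid part is thus at least
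\[
c\iint|\phi'||\hat V|^2-C\iint\phi|\hat V|^2 .
\]

\emph{Step 2. The viscous terms.} After integration by parts, the interior term is
\[
\nu\iint\partial_x(\phi\omega\hat\sE)\cdot\hat\sG^1+\partial_z(\phi\omega\hat\sE)\cdot\hat\sG^2 .
\]
The first components of $\sG^1,\sG^2$ vanish, and the other three components of $\sE$ depend only on $V'$. So no derivative of $\hat\tau$ occurs. The fluxes are linear in the gradient of $(\bu,T)$, with coefficients depending on $V$. Recall that $|\nabla\bar V|+|\nabla\omega|\lesssim1/\e$, and that
\[
\nabla_V(\bu/T):\bS-\nabla_V(1/T)\cdot Q=\frac{\bS:\nabla_V\bu}T+\frac{\kappa|\nabla_VT|^2}{T^2}.
\]
Applying this algebraic identity to the gradient of $(\hat\bu,\hat T)$, we bound the integrand, including the factor $\nu$, from below by
\[
c\nu\phi\big(|\operatorname{sym}\nabla_V\hat\bu|^2+|\nabla\hat T|^2\big)-C\big(\e\phi+\nu|\phi'|\big)|\hat V|\big(|\nabla\hat V'|+\e^{-1}|\hat V|\big).
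\]
Divide $\Sigma$ into rectangles with sides comparable to $\delta_0\e$. On each of them $V$ is within $C\delta_0$ of a constant, and $\phi$ is comparable to a constant. We freeze the coefficients of $\nabla_V$ and apply Korn's inequality on the corresponding parallelogram. For small fixed $\delta_0$ this yields
\[
\nu\iint\phi|\nabla\hat V'|^2\lesssim\nu\iint\phi\big(|\operatorname{sym}\nabla_V\hat\bu|^2+|\nabla\hat T|^2\big)+\iint\phi|\hat V|^2 .
\]
For any $a>0$ we also have
\[
\nu|\phi'||\hat V||\nabla\hat V'|\le a|\phi'||\hat V|^2+a^{-1}(Ck+\nu\Lambda)\,\nu\phi|\nabla\hat V'|^2 .
\]
Choose $a$ small and then $k$ small. The interior terms of Steps 1 and 2 together are then at least
\begin{equation}\label{interior}
c\iint\big(|\phi'||\hat V|^2+\nu\phi|\nabla\hat V'|^2\big)-C\iint\phi|\hat V|^2 .
\end{equation}

\emph{Step 3. The boundary terms.} At the outlet the integrand is
\[
\phi\omega\big(\eta-\nu\hat\sE\cdot\hat\sG^1\big)=\phi\omega\big(\eta-\hat\sE\cdot d_L\big)\ge-C\phi|d_L|^2 .
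\]
At the inlet $\nu\hat\sG^1=\hat\sW-d_0$, so the integrand is
\[
\phi\omega\big(\hat\sE\cdot\hat\sW-\eta-\hat\sE\cdot d_0\big)\ge-C\phi|d_0|^2 .
\]
On the walls, $\bu$ and $\bar\bu$ are multiples of the same vector $b$. Only $\hat\sG^w$ therefore enters $\hat\sE\cdot\hat\sG^2$, and the integrand is $O(\phi|\hat V'||d_w|)$. We combine Young's inequality with the trace inequality
\[
\e|\hat V'(x,z_\pm)|^2\lesssim\int\big(|\hat V'|^2+\nu|\partial_z\hat V'|^2\big)\,dz .
\]
The wall term is then bounded by a small multiple of $\nu\iint\phi|\nabla\hat V'|^2$, plus $C\iint\phi|\hat V|^2+C\e^{-1}\|d_w\|_{L^2}^2$.

\emph{Step 4. Conclusion.} The source contributes at most $C\iint\phi(|f|^2+|\hat V|^2)$. Now fix $\Lambda$ so large that the first term of \eqref{interior} absorbs all multiples of $\iint\phi|\hat V|^2$. We obtain
\[
\frac1\nu\iint_{|x-x_0|<\nu}|\hat V|^2+\nu\iint|\nabla\hat V'|^2\lesssim\mathcal D .
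\]
Since $\hat\tau_x=\hat\theta_z+f_1$, also $\nu\iint|\hat V_x|^2\lesssim\mathcal D$. The trace inequality on the strip $|x-x_0|<\nu$ gives \eqref{energy}.
\end{proof}

\begin{remark}\label{rem:inj}
Under the same assumptions, $\cF'(\bar V)$ is injective. Indeed, if $\cF'(\bar V)\dot V=0$, then \eqref{energy} applied to $\bar V+s\dot V$ gives $s^2\|\dot V\|_{L^2}^2=O(s^4)$ as $s\to0$.
\end{remark}

\subsection{Estimates at the scale $\nu$}
From now on $\bar V$ is the state of Proposition \ref{prop:app}. Fix a constant state $V_*$ with $\theta=0$ and $u>c$, and put
\[
V_s=(1-s)\bar V+sV_*,\qquad0\le s\le1,\qquad\qquad|\dot V|_0=\sup_{\mathcal Q}\|\dot V\|_{L^2(\mathcal Q)} .
\]
The formula for $\cF$ does not involve $g_\pm$, so each $\cF'(V_s)$ maps $\cX$ to $\cY$. The next estimate does not use the condition $u>c$. Its proof follows the tangential energy method of Matsumura and Nishida \cite{MN}.

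\begin{proposition}\label{prop:loc}
If $R_0$ is fixed large enough, then for small $\nu$, all $s\in[0,1]$ and all $\dot V\in\cX$,
\begin{equation}\label{loc}
\|\dot V\|_{\cX}\lesssim\|\cF'(V_s)\dot V\|_{\cY}+|\dot V|_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction of the model problems.} Linearize at a constant state, and let $\dot V$ have compact support in the closure of one of the following domains: the plane; a half-plane bounded by a wall, the inlet or the outlet; or a quadrant, in which case $\theta=0$ and the wall conditions are homogeneous. Let $M$ be the global norm of the data, in the spaces of Section \ref{sec:spaces}, plus $\|\dot V'\|_{H^1}+\|\dot\tau\|_{L^2}$. We claim that
\begin{equation}\label{model}
\|\dot\tau\|_{\mathcal A}+\|\dot V'\|_{H^2}\lesssim M .
\end{equation}
Use the variables $(x_1,x_2)=(X,\theta X+\tau Z)$, with gradient $\nabla=(\partial_1,\partial_2)$. Put $w=(\dot u,\dot v)$ and $\sigma=\dot\rho/\rho$, so that $\dot\tau=-\tau(\sigma+w_1/u)$. Moving lower order terms to the right, we can write the equations as
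\begin{equation}\label{stokes}
\bu\cdot\nabla\sigma+\dv w=f_0,\qquad-\dv\bS(w)+p\nabla\sigma=F,\qquad-\kappa\Delta\dot T=f_2,
\end{equation}
where $\|f_0\|_{H^1}+\|F\|_{L^2}+\|f_2\|_{L^2}\lesssim M$. In the last equation we have used the first to eliminate $\bu\cdot\nabla\sigma$.

The quadrant reduces by reflection to the half-plane bounded by the inlet or the outlet. In each half-plane the normal derivative of $\dot T$ is $O(M)$ in $H^{1/2}$. So $\|\dot T\|_{H^2}\lesssim M$ by the theory of the Neumann problem.

Along a wall, $\bu$ is tangent, $w\cdot\mathbf n=0$, and the tangential stress is $O(M)$ in $H^{1/2}$. We subtract a field in $H^2$ to remove this stress, rotate, and reflect. This reduces the wall to the case of the plane.

On the inlet and the outlet, $\bS(w)e_1$ is $O(M)$ in $H^{1/2}$. After subtracting a field in $H^2$ that vanishes on the boundary, we may assume $\bS(w)e_1=0$. On the inlet we have in addition
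\begin{equation}\label{inl}
\|\partial_2\sigma\|_\partial\lesssim M+\|\partial_2w\|_\partial,
\end{equation}
where $\|\cdot\|_\partial$ is the $L^2$ norm on the boundary. It remains to treat these two half-planes and the plane. In the plane the boundary terms below are absent.

\emph{Step 2. Proof of \eqref{model}.} By mollification we may assume smoothness in $x_2$. Norms without a subscript are $L^2$ norms. Differentiate the second equation of \eqref{stokes} in $x_2$, multiply by $\partial_2w$, and use the first equation. This gives
\begin{multline*}
\iint\bS(\partial_2w):\nabla\partial_2w+p\int_\partial\Big(\frac12(\bu\cdot\mathbf n)(\partial_2\sigma)^2+\partial_2\sigma\,\partial_2w\cdot\mathbf n\Big)\\
=\iint\big(p\,\partial_2\sigma\,\partial_2f_0-F\cdot\partial_2^2w\big).
\end{multline*}
On the outlet $\bu\cdot\mathbf n>0$, and on the inlet we use \eqref{inl}. For every $a>0$ we have $\|\partial_2w\|_\partial\le a\|\nabla\partial_2w\|+C_aM$. Korn's inequality therefore yields
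\begin{equation}\label{tan}
\|\nabla\partial_2w\|^2+\|\partial_2\sigma\|_\partial^2\lesssim M^2+M\|\partial_2\sigma\| .
\end{equation}
The second component of the momentum equation has the form
\[
p\,\partial_2\sigma=\mu\,\partial_1^2w_2+O(|\nabla\partial_2w|+|F|).
\]
Multiply it by $\partial_2\sigma$, and note that
\[
\iint\partial_1^2w_2\,\partial_2\sigma=\iint\partial_1\partial_2w_2\,\partial_1\sigma+\int_\partial n_1\,\partial_1w_2\,\partial_2\sigma .
\]
On the boundary $\partial_1w_2=-\partial_2w_1$. By the first equation of \eqref{stokes} and $u>0$, we have $\|\partial_1\sigma\|\lesssim M+\|\partial_2\sigma\|$. Hence
\[
\|\partial_2\sigma\|^2\lesssim\|\nabla\partial_2w\|^2+\|\partial_2\sigma\|_\partial^2+M^2 .
\]
With \eqref{tan}, this gives $\|\nabla\sigma\|+\|\nabla\partial_2w\|\lesssim M$. The momentum equation then bounds $\partial_1^2w$. Finally, the equation for $\dot\tau_X-\dot\theta_Z$ bounds $\dot\tau_X$ in $H^1$. This proves \eqref{model}, uniformly for states in a compact set. By interpolation, $\|\dot V'\|_{H^1}$ may be replaced by $\|\dot V'\|_{L^2}$ in $M$.

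\emph{Step 3. Localization.} Given a box $\mathcal Q$, take a cutoff $\chi_{\mathcal Q}$ equal to $1$ on $\mathcal Q$ and supported in a square of side $4R_0$. Choose it with derivatives $O(1/R_0)$ and with $\partial_Z\chi_{\mathcal Q}=0$ near the walls. For small $\nu$, its support meets at most one wall and one end. If it meets both, it lies over a flat part. Freeze $V_s$ at a point of the support, chosen on the wall if the support meets one, and apply \eqref{model} to $\chi_{\mathcal Q}\dot V$.

By \eqref{H}, $V_s$ differs from the frozen state by $O(\e)$ in the rescaled $C^2$ norm on the support. Every commutator with $\chi_{\mathcal Q}$ contains a derivative of $\chi_{\mathcal Q}$. Taking the supremum over $\mathcal Q$, we find
\[
\|\dot V\|_{\cX}\le C_{R_0}\big(\|\cF'(V_s)\dot V\|_{\cY}+|\dot V|_0\big)+\big(CR_0^{-1}+C_{R_0}\e\big)\|\dot V\|_{\cX},
\]
where $C$ does not depend on $R_0$. Choose $R_0$ large and then $\nu$ small.
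\end{proof}

\begin{lemma}\label{lem:iso}
The operator $\cF'(\bar V):\cX\to\cY$ is an isomorphism.
\end{lemma}

\begin{proof}
For fixed $\nu$, the space $\cX$ embeds compactly in $L^2$. By \eqref{loc}, each $\cF'(V_s)$ has closed range and finite-dimensional kernel. The index is therefore independent of $s$. In view of Remark \ref{rem:inj}, it suffices to show that $\cF'(V_*)$ is bijective.

It is injective by Remark \ref{rem:inj}, applied to the constant state in a straight duct. To prove surjectivity, we first remove the wall data by subtracting an element of $\cX$. We then expand $\dot\tau,\dot u,\dot T$ in cosine series and $\dot\theta$ in a sine series in $z-z_-$. Each nonzero mode satisfies one first order and three second order ordinary differential equations in $x$, with seven boundary conditions. The zero mode has no $\dot\theta$, and gives a system of total order five with five conditions. These two-point problems have trivial kernel, so they are solvable. The range of $\cF'(V_*)$ is thus dense, and since it is closed, it is all of $\cY$.
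\end{proof}

\section{Existence of Solutions and the Vanishing Viscosity Limit}

We use the following form of the degree modulo two, due to Smale \cite{Sm}; see also \cite{ET}.

\begin{lemma}\label{lem:deg}
Let $\mathcal O$ be an open ball in a separable Banach space. Let $\cF$ be a map into another separable Banach space which is continuous and proper on $\overline{\mathcal O}$, and is a smooth Fredholm map of index zero in $\mathcal O$. Then all regular values in one connected component of the complement of $\cF(\partial\mathcal O)$ have finitely many preimages, and the numbers of preimages have the same parity.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
Let $P=(0,\sW_{in},0,0)$. Problem B is the equation $\cF(V)=P$. Since $\bar V=V^0$ at $x=0$,
\[
P-\cF(\bar V)=\big(-\nu\cR(\bar V),\ D+\nu\bar\sG^1|_{x=0},\ -\nu\bar\sG^1|_{x=L},\ -\nu\bar\sG^w\big).
\]
By Proposition \ref{prop:app}, we have $\|\nu\bar\sG^1\|_{L^2_z}\lesssim\e^{3/2}$ at both ends and $|\nu\bar\sG^w|\lesssim\nu$ on the walls. Also $|\cR(\bar V)|\lesssim1$ by \eqref{H}. With $\mathcal D$ formed from these data, we obtain
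\begin{equation}\label{size}
\mathcal D\lesssim\|D\|_{L^2}^2+\e^{5/2},\qquad\|P-\cF(\bar V)\|_{\cY}\lesssim\delta+\e .
\end{equation}
Part (ii) follows from the first bound and Propositions \ref{prop:app} and \ref{prop:en}.

For part (i), let $\mathcal O=\{V\in\bar V+\cX:\|V-\bar V\|_{\cX}<\delta_1\}$. Choose $\delta_1>0$ independent of $\nu$ and so small that Proposition \ref{prop:en} applies on $\overline{\mathcal O}$. On this ball, $\|\cF'(V)-\cF'(\bar V)\|\lesssim\delta_1$. After decreasing $\delta_1$, estimate \eqref{loc} therefore holds for every $\cF'(V)$, and
\begin{equation}\label{diff}
\|V_1-V_2\|_{\cX}\lesssim\|\cF(V_1)-\cF(V_2)\|_{\cY}+|V_1-V_2|_0,\qquad V_1,V_2\in\overline{\mathcal O}.
\end{equation}
By Lemma \ref{lem:iso} and the continuity of the index, $\cF$ is Fredholm of index zero in $\mathcal O$. By \eqref{diff} and the compact embedding in $L^2$, it is proper on $\overline{\mathcal O}$.

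Suppose that $V\in\overline{\mathcal O}$ and $\cF(V)=(1-t)\cF(\bar V)+tP$ for some $t\in[0,1]$. From \eqref{energy} and \eqref{size},
\begin{equation}\label{L2}
\sup_x\|V-\bar V\|_{L^2_z}\lesssim\e\,(\delta+\e^{1/4}).
\end{equation}
A box has width at most $R_0\nu$ in $x$, and $dX\,dZ=\nu^{-2}dx\,dz$. Hence
\[
|V-\bar V|_0\lesssim\nu^{-1/2}\sup_x\|V-\bar V\|_{L^2_z}\lesssim\delta+\e^{1/4}.
\]
Now \eqref{diff} and \eqref{size} give
\begin{equation}\label{apriori}
\|V-\bar V\|_{\cX}\lesssim\delta+\nu^{1/8}.
\end{equation}
If $\delta_*$ and $\nu_0$ are small, then $V\notin\partial\mathcal O$. So $\cF(\bar V)$ and $P$ lie in the same component of the complement of $\cF(\partial\mathcal O)$.

By \eqref{energy}, $\bar V$ is the only preimage of $\cF(\bar V)$ in $\overline{\mathcal O}$, and by Lemma \ref{lem:iso} it is a regular point. If $P$ had no preimage, it would be a regular value with an even number of preimages, contrary to Lemma \ref{lem:deg}. Thus Problem B has a solution in $\mathcal O$. The estimates in (i) follow from \eqref{L2}, \eqref{apriori} and Proposition \ref{prop:app}(iii).
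\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sW_{in}$ be given by \eqref{data}. Its third component vanishes on the walls. By the choice of $h_\pm$, the function $D$ vanishes outside the wall strips and a strip $|z|\le C\e$. In these strips $|D|\lesssim\e$ and $|D_z|\lesssim1$. Hence $\delta\lesssim\e^{1/2}$, and Theorem \ref{thm:lag} gives a solution $V$ with
\begin{equation}\label{final}
\|V-V^0\|_{L^\infty}\lesssim\nu^{1/8},\qquad\sup_x\|V-V^0\|_{L^2_z}\lesssim\e .
\end{equation}
In particular $u>c$. Define
\[
y(x,z)=g_-(x)+\int_{z_-}^z\tau(x,z')\,dz'.
\]
Since $\tau_x=\theta_z$ and $\theta=g_\pm'$ on the walls, we have $y_x=\theta$ and $y(x,z_+)=g_+(x)$. So $(x,z)\mapsto(x,y)$ is a $C^1$ diffeomorphism of $\overline\Sigma$ onto $\overline\Omega$, uniformly bi-Lipschitz in $\nu$. Because $\mathcal A$ multiplies $H^1$ into itself, $\nabla_V(\bu,T)$ is in $H^1$. We obtain a solution of Problem A with $\psi^\nu=z$. Assertion (iii) follows from \eqref{comp} and \eqref{final}.

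By \eqref{comp} and \eqref{final}, $\tau$ differs from its Euler counterpart by $O(\e)$ in $L^1_z$, for every $x$. Hence $\psi^\nu$ differs from the Euler stream function by $O(\e)$, uniformly in $\Omega$. At the point $(x,y)$ we therefore have
\[
|\sU^0(x,\psi^\nu)-\sU^e|\lesssim\e+(1+d/\e)^{-2}.
\]
For the components $p$ and $\theta$, which are Lipschitz across $\Gamma_{cd}$, the difference is $O(\e)$. Together with \eqref{final}, this proves (i). It also proves the upper bound in (ii), since interpolation in \eqref{final} gives $\|V-V^0\|_{L^r_z}\lesssim\e^{1/r}$.

For each $x$, the curve $\zeta\mapsto\sU^L(x,\zeta)$ is uniformly Lipschitz and joins two states that are a fixed distance apart. On some interval of fixed length in a bounded range of $\zeta$, it therefore stays a fixed distance from both. By (iii), $|U^\nu-U^e|\ge c>0$ on a $y$-interval of length at least $c\e$. This is the lower bound in (ii).
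\end{proof}

\begin{thebibliography}{99}

\bibitem{Bae} M. Bae, Stability of contact discontinuity for steady Euler system in infinite duct, \emph{Z. Angew. Math. Phys.} 64 (2013).

\bibitem{Ch} D. R. Chapman, Laminar mixing of a compressible fluid, NACA Report 958 (1950).

\bibitem{CHWX} G.-Q. Chen, F. Huang, T.-Y. Wang and W. Xiang, Steady Euler flows with large vorticity and characteristic discontinuities in arbitrary infinitely long nozzles, \emph{Adv. Math.} 346 (2019).

\bibitem{CZZ} G.-Q. Chen, Y. Zhang and D. Zhu, Stability of compressible vortex sheets in steady supersonic Euler flows over Lipschitz walls, \emph{SIAM J. Math. Anal.} 38 (2007).

\bibitem{CDY} J. Chen, X. Deng and X. You, Steady Euler flows with contact discontinuities in infinitely long nozzles, arXiv:2607.04804.

\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).

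\bibitem{Dan} P. V. Danckwerts, Continuous flow systems. Distribution of residence times, \emph{Chem. Eng. Sci.} 2 (1953).

\bibitem{Di} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979).

\bibitem{ET} K. D. Elworthy and A. J. Tromba, Differential structures and Fredholm maps on Banach manifolds, \emph{Proc. Sympos. Pure Math.} 15, Amer. Math. Soc., 1970.

\bibitem{GZ} C. Gao and L. Zhang, On the steady Prandtl boundary layer expansions, arXiv:2001.10700.

\bibitem{GI} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{GW} Y. Guo and Y. Wang, Validity of Prandtl expansion for steady compressible Navier--Stokes--Fourier flows, arXiv:2501.13360.

\bibitem{HKWX1} F. Huang, J. Kuang, D. Wang and W. Xiang, Stability of supersonic contact discontinuity for two-dimensional steady compressible Euler flows in a finite nozzle, \emph{J. Differential Equations} 266 (2019); arXiv:1804.04769.

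\bibitem{HKWX2} F. Huang, J. Kuang, D. Wang and W. Xiang, Stability of transonic contact discontinuity for two-dimensional steady compressible Euler flows in a finitely long nozzle, \emph{Ann. PDE} 7 (2021).

\bibitem{HLM} F. Huang, J. Li and A. Matsumura, Asymptotic stability of combination of viscous contact wave with rarefaction waves for one-dimensional compressible Navier--Stokes system, \emph{Arch. Ration. Mech. Anal.} 197 (2010).

\bibitem{HWY} F. Huang, Y. Wang and T. Yang, Vanishing viscosity limit of the compressible Navier--Stokes equations for solutions to a Riemann problem, \emph{Arch. Ration. Mech. Anal.} 203 (2012).

\bibitem{KK} J. R. Kweon and R. B. Kellogg, Compressible Navier--Stokes equations in a bounded domain with inflow boundary condition, \emph{SIAM J. Math. Anal.} 28 (1997).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

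\bibitem{LYZ} S. Li, T. Yang and Z. Zhang, Structural stability of boundary layers in the entire subsonic regime, arXiv:2501.16268.

\bibitem{Lo} R. C. Lock, The velocity distribution in the laminar boundary layer between parallel streams, \emph{Quart. J. Mech. Appl. Math.} 4 (1951).

\bibitem{Lu} H. Lu, Vanishing viscosity limit to vortex sheet for the isentropic compressible circularly symmetric 2D flow, arXiv:1906.10599.

\bibitem{Ma} S. Ma, Zero dissipation limit to strong contact discontinuity for the 1-D compressible Navier--Stokes equations, \emph{J. Differential Equations} 248 (2010).

\bibitem{MN} A. Matsumura and T. Nishida, Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids, \emph{Comm. Math. Phys.} 89 (1983).

\bibitem{MP} P. B. Mucha and T. Piasecki, Compressible perturbation of Poiseuille type flow, \emph{J. Math. Pures Appl.} 102 (2014).

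\bibitem{PP} T. Piasecki and M. Pokorn\'y, Strong solutions to the Navier--Stokes--Fourier system with slip-inflow boundary conditions, \emph{Z. Angew. Math. Mech.} 94 (2014).

\bibitem{SV} D. Serre and A. Vasseur, About the relative entropy method for hyperbolic systems of conservation laws, \emph{Contemp. Math.} 658, Amer. Math. Soc., 2016.

\bibitem{Sm} S. Smale, An infinite dimensional version of Sard's theorem, \emph{Amer. J. Math.} 87 (1965).

\bibitem{Ti} L. Ting, On the mixing of two parallel streams, \emph{J. Math. and Phys.} 38 (1959).

\bibitem{WY} Y.-G. Wang and F. Yu, Structural stability of supersonic contact discontinuities in three-dimensional compressible steady flows, \emph{SIAM J. Math. Anal.} 47 (2015).

\end{thebibliography}

\end{document}
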